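\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Arg}{Arg}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\title{The planar planted matching problem:\\ Sharp threshold and Nelson--Kosterlitz inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

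\begin{document}
\maketitle

\begin{abstract}
Particles form a Poisson process of density $\rho$ in the plane and move independently. Their positions before and after the move are observed, without labels, in a window of side $L$. We prove that this planted matching problem has a sharp threshold $\rho_c\in(0,\infty)$. For $\rho<\rho_c$, a posterior sample differs from the hidden matching along cycles and paths of diameter $O(\log L)$, and the total displacement can be estimated with mean squared error $O(L)$. For $\rho\ge\rho_c$, with probability bounded away from zero an error path spans a distance of order $L$, and every estimator of the total displacement has mean squared error at least $(1/\pi-o(1))L^2$ per coordinate. The constant $1/\pi$ does not depend on the law of the displacements, and it is the size of the jump predicted by Kosterlitz--Thouless theory. For Gaussian displacements it follows that removing the labels costs a vanishing fraction of the Fisher information about the drift if and only if $\rho<\rho_c$.
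\end{abstract}

\tableofcontents

\section{Introduction}

Write $\Lambda_L=[-L/2,L/2]^2$. A \emph{pair} $(x,y)\in\R^2\times\R^2$ represents a particle at $x$ in a first frame and at $y$ in a second. Its \emph{length} is $|y-x|$, and it \emph{touches} a set $U$ if $x\in U$ or $y\in U$. Throughout, $p$ is a bounded probability density on $\R^2$ that is invariant under rotation by $\pi/2$, is bounded away from zero near the origin, and satisfies $\int e^{\alpha|z|}p(z)\dd z<\infty$ for some $\alpha>0$. We put $\sigma^2=\int z_1^2\,p(z)\dd z$. The main example is $N(0,\sigma^2I)$.

\begin{definition}[Planar planted matching]
Let $M^*$ be a Poisson process of pairs with intensity $\nu(\mathrm{d}x,\mathrm{d}y)=\rho\,p(y-x)\dd x\dd y$. Let $X$ and $Y$ be the sets of its first and second endpoints, and put $D(U)=(X\cap U,Y\cap U)$. We observe $D(\Lambda_L)$ and wish to make inferences about the set $M^*_L$ of pairs that touch $\Lambda_L$.
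\end{definition}

Planted matchings were introduced in \cite{CKKVZ} to model this situation, with the aim of learning the motion of a fluid from images of tracer particles. The theory then developed for a simplified model with independent edge weights \cite{MMX,SSZ}. For that model, Ding, Wu, Xu and Yang \cite{DWXY} proved that almost perfect recovery has a sharp threshold at $\sqrt d\,B(\mathcal P,\mathcal Q)=1$. Here $d$ is the mean degree and $B$ is the Bhattacharyya coefficient of the planted and unplanted weight laws. Recovery fails beyond that threshold because macroscopic alternating cycles acquire posterior mass.

Less is known for the geometric model. In fixed dimension, nearby particles are confused with positive probability at every fixed density, so almost perfect recovery requires $\rho\to0$; see \cite{KNW,SO}. Any threshold at positive density must therefore concern the large-scale structure of the posterior. Fan, Wee and Yang \cite{FWY} analyzed the posterior in dimension one. They asked whether its long-range correlations undergo a phase transition in dimension two or more. We answer this question in the plane, for the model above.

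We measure large-scale errors in two ways. The first is the error in the \emph{total displacement}. For a square $U$, let
\[
J(U)=\sum_{(x,y)\in M^*\text{ touching }U}(y-x),\qquad \hat J(U)=\E[J(U)\mid D(U)],\qquad N(U)=J(U)-\hat J(U).
\]
By symmetry the covariance matrix of $N(\Lambda_L)$ is $s_L(\rho)L^2I$, where
\begin{equation}\label{eq:sL}
s_L(\rho)=\frac1{L^2}\min_F\E\Big[\big(J_1(\Lambda_L)-F(D(\Lambda_L))\big)^2\Big].
\end{equation}
Rematching along an alternating cycle does not change $J$, so local confusions do not contribute to $s_L$. In the language of physics $s_L$ is a stiffness; compare the winding-number formula for the superfluid density \cite{PC}.

The second measure is geometric. Let $\tilde M_L$ be a posterior sample, that is, a conditionally independent copy of $M^*_L$ given $D(\Lambda_L)$. We call the connected components of the graph $M_L^*\triangle\tilde M_L$ \emph{error components}, and draw their edges as straight segments. Each is an alternating cycle in $\Lambda_L$, or an alternating path whose two ends are its only vertices outside $\Lambda_L$.

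\subsection{Main results}

\begin{theorem}[Sharp threshold and jump]\label{thm:main}
The limit $s(\rho)=\lim_{L\to\infty}s_L(\rho)$ exists for every $\rho>0$, and $s(\rho)/\rho$ is nondecreasing. There is a critical density $\rho_c=\rho_c(p)$ with $1/(\pi\sigma^2)\le\rho_c<\infty$ such that
\[
s(\rho)=0\quad\text{for }\rho<\rho_c,\qquad\qquad s(\rho)\ge\frac1\pi\cdot\frac{\rho}{\rho_c}\quad\text{for }\rho\ge\rho_c .
\]
\end{theorem}

Thus $s$ jumps by at least $1/\pi$ at $\rho_c$, whatever $p$ is. The next result shows that macroscopic error paths appear at the same density, with no intermediate phase.

\begin{theorem}[Error components]\label{thm:paths}
The following hold with constants $c,C>0$ depending only on $p$ and $\rho$.
\begin{enumerate}[(a)]
\item If $\rho<\rho_c$, then for all $L\ge1$, $t\ge0$ and every unit disc $B$,
\begin{equation}\label{eq:exp}
\P\{\text{some error component meets $B$ and has diameter at least }t\}\le Ce^{-ct}.
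\end{equation}
Moreover $s_L\le C/L$, and with probability tending to one all error components have diameter at most $C\log L$.
\item If $\rho\ge\rho_c$, then for all large $L$, with probability at least $c$, some error path has its two ends at distance at least $cL$.
\end{enumerate}
\end{theorem}

The threshold also answers a statistical question behind particle tracking: how much is lost by not knowing which particle is which?

\begin{corollary}[The value of the labels]\label{cor:fisher}
Let the displacements have law $N(\mu,\sigma^2I)$. The ratio of the Fisher information about $\mu_1$ in $D(\Lambda_L)$ to that in $M^*_L$, both at $\mu=0$, converges to $1-s(\rho)/(\rho\sigma^2)$. This limit equals $1$ for $\rho<\rho_c$ and is at most $1-1/(\pi\rho_c\sigma^2)$ for $\rho\ge\rho_c$.
\end{corollary}

Two remarks place these results in context.

\begin{remark}[Comparison with independent weights]
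Give the edge $(x,y)$ the weight $y-x$ and pretend that the weights are independent. The threshold of \cite{DWXY} then reads $\sqrt\rho\int\sqrt p=1$, which is $\rho=1/(8\pi\sigma^2)$ for Gaussian $p$. By Theorems~\ref{thm:main} and~\ref{thm:paths}, macroscopic errors in the plane require a density at least eight times as large.
\end{remark}

\begin{remark}[The constant $1/\pi$]
Nelson and Kosterlitz \cite{NK} predicted that the stiffness jumps by $2/\pi$ at a Kosterlitz--Thouless transition \cite{KT}. For inference problems with a conserved charge, replica calculations predict a transition of the same kind with the jump halved to $1/\pi$ \cite{Barratt}; see \cite{Hauser} for field theory and simulations for diffusing particles. We prove the lower bound with this constant. We do not prove the expected equality $s(\rho_c)=1/\pi$, nor that the correlation length has an essential singularity.

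The rigorous theory of the transition begins with \cite{FS}. For models without disorder, discontinuity and dichotomy theorems are proved in \cite{Chayes,Lammers}, and the critical exponent of the XY model is determined in \cite{OAI}. The closest theorem on inference that we know is due to Garban and Sep\'ulveda \cite{GS}. They show that a Gaussian free field can be reconstructed from its values modulo $2\pi/T$ for small $T$ but not for large $T$, without identifying the two thresholds.
\end{remark}

\subsection{Proof techniques}

The proof has three main steps.

\emph{The value of $s$ cannot lie in $(0,1/\pi)$.} A sum of estimators computed in small blocks attains the error $s$ asymptotically. We then build statistics of the unlabeled data by placing a vortex and an antivortex in the window and correcting their phases with the block estimators. When $2\pi s<2$, the normalized average of these statistics over the vortex positions is bounded in $L^2$. It is also correlated with the remaining error, which contradicts optimality unless $s=0$. This is a statistical form of the energy--entropy argument of \cite{KT}. The average is a discrete analogue of imaginary multiplicative chaos, which Aru and Junnila \cite{AJ} showed to determine the gradient of its underlying field.

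\emph{At high density $s>0$.} We bound from below the Bhattacharyya coefficient between configurations that have the same data and whose total currents differ by one unit. A Fourier transform of the square root of the law turns this impossibility statement into the task of \emph{constructing} an estimator for a circle-valued problem with small noise. This idea is the duality of channels in quantum information theory \cite{Renes}. The estimator is a hierarchical decoder, in the spirit of the multiscale analyses in \cite{FS,BH}.

\emph{If $s=0$, error components have exponential tails.} In this case the number of particles crossing an annulus can be estimated from the data in the annulus. Using many concentric annuli, we can detect a single unmatched point with polynomially small error probability. A path-switching argument of the kind used for matchings in \cite{HL} converts a long error path into two widely separated unmatched points. A Peierls argument finishes the proof.

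\subsection{Organization}

Section~\ref{sec:positive} proves that $s$ exists and avoids $(0,1/\pi)$. Section~\ref{sec:negative} proves positivity at high density, using a decoding lemma established in Section~\ref{sec:unwrap}. Section~\ref{sec:proof} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:fisher}, and Section~\ref{sec:paths} proves Theorem~\ref{thm:paths}. Appendix~\ref{app} records the standard facts about Poisson processes that we use. Constants $c,C$ may change from line to line. They depend only on $p$ and $\rho$, and in Section~\ref{sec:unwrap} they are absolute.

\section{Positive results via block and vortex statistics}\label{sec:positive}

\subsection{Block estimators}

For large $\ell$, tile the plane by the \emph{cells} $Q$ of the grid $\ell\Z^2$. Let $z_Q$ be the center of $Q$ and let $Q^\circ$ be the concentric \emph{inner square} of side $\ell-\sqrt\ell$. Put $\hat J_Q=\hat J(Q^\circ)$ and $N_Q=N(Q^\circ)$. In this subsection $\epsilon_\ell$ denotes any quantity that tends to $0$ as $\ell\to\infty$, uniformly for $\rho$ in bounded sets.

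\begin{lemma}\label{lem:block}
Let $g\in L^1(\nu)\cap L^2(\nu)$ satisfy $g(x,y)=-g(y,x)$. Let $a_Q\in\R^2$ vanish for all but finitely many cells, and put $g_a(x,y)=\sum_Q a_Q\cdot(y-x)\one\{(x,y)\text{ touches }Q^\circ\}$. Then
\[
\Big\|\sum_{M^*}g-\sum_Qa_Q\cdot\hat J_Q\Big\|_2\le\|g-g_a\|_{L^2(\nu)}+\Big((s_{\ell-\sqrt\ell}+\epsilon_\ell)\,\ell^2\sum_Q|a_Q|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The random variable on the left is $\sum_{M^*}(g-g_a)+\sum_Qa_Q\cdot N_Q$. The first term has norm $\|g-g_a\|_{L^2(\nu)}$ by \eqref{eq:campbell}.

For $Q\ne Q'$, let $E$ be the event that some pair touches both inner squares. If these are at distance $t\ge\sqrt\ell$, then $\P(E)\le C\ell^2e^{-\alpha t}$. The centered vectors $N_Q$ and $N_{Q'}$ are independent given $E^c$. By \eqref{eq:moments} and H\"older's inequality, their covariances are therefore at most $C\ell^2\P(E)^{1/2}$ in absolute value. The sum of these bounds over $Q'\ne Q$ is at most $\epsilon_\ell\ell^2$, which gives the bound on the second term.
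\end{proof}

Fix a smooth function $f$ with $f=1$ on $\{|z|\le1\}$ and $f=0$ on $\{|z|\ge2\}$.

\begin{lemma}\label{lem:limit}
\begin{enumerate}[(a)]
\item The limit $s(\rho)$ exists, is upper semicontinuous, and is at most $\rho\sigma^2$. The ratio $s(\rho)/\rho$ is nondecreasing.
\item Suppose $s(\rho)=0$ and let $\delta>0$. For all large $t$ there is a function $F_t$ of the data in the annulus $\{t/2\le|z|\le3t\}$ such that
\begin{equation}\label{eq:St}
S_t=\sum_{y\in Y}f(y/t)-\sum_{x\in X}f(x/t)-F_t
\end{equation}
satisfies $\P\{|S_t|\ge1/2\}\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $g=L^{-1}(y-x)_1\one\{(x,y)\text{ touches }\Lambda_L\}$, and take $a_Q=e_1/L$ for $Q\subset\Lambda_L$ and $a_Q=0$ otherwise. Then $|g-g_a|\le|y-x|/L$. A pair with $g\neq g_a$ touches $\Lambda_L$, and either has length at least $\sqrt\ell$ or has an endpoint in $\Lambda_L$ outside the chosen inner squares. Hence $\|g-g_a\|_{L^2(\nu)}^2\le\epsilon_\ell+C\ell/L$. Since $s_L\le L^{-2}\Var J_1(\Lambda_L)=\rho\sigma^2+O(1/L)$, Lemma~\ref{lem:block} gives
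\begin{equation}\label{eq:subadd}
\limsup_{L\to\infty}s_L\le s_{\ell-\sqrt\ell}+\epsilon_\ell .
\end{equation}
Taking the lower limit in $\ell$ shows that $s$ exists, and $s\le\rho\sigma^2$.

In \eqref{eq:sL} we may take the infimum over bounded $F$, and for each such $F$ the expectation is continuous in $\rho$. So each $s_L$ is upper semicontinuous. By \eqref{eq:subadd}, so is $s$.

Finally, keep each pair independently with probability $\theta$. Given the kept pairs, the conditional expectation of $N_1(\Lambda_L)$ is the first coordinate of their total displacement minus a function of their unlabeled data. By \eqref{eq:thin}, $s_L(\theta\rho)\le\theta s_L(\rho)$.

(b) Take $g(x,y)=f(y/t)-f(x/t)$, $a_Q=t^{-1}\nabla f(z_Q/t)$ and $F_t=\sum_Qa_Q\cdot\hat J_Q$. Let $k(x,y)\le2$ be the number of inner squares that the pair touches, and put $g_0=t^{-1}\nabla f(x/t)\cdot(y-x)$. By Taylor's formula, $g-g_0$ and $g_a-kg_0$ tend to $0$ in $L^2(\nu)$ as $t\to\infty$ with $\ell$ fixed. Also $k=1$ unless $x$ lies in no inner square or $|y-x|\ge\sqrt\ell$. Lemma~\ref{lem:block} now gives $\limsup_t\E S_t^2\le C(s_{\ell-\sqrt\ell}+\epsilon_\ell)$. Choose $\ell$ large and apply Markov's inequality.
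\end{proof}

\subsection{Improving the block estimator}

\begin{proposition}\label{prop:gap}
For every $\rho$, either $s(\rho)=0$ or $s(\rho)\ge1/\pi$.
\end{proposition}

\begin{proof}
Suppose $0<s<1/\pi$. We let $L\to\infty$ and set
\[
\eta=\frac{1-\pi s}2,\qquad\ell=\lceil\log^4L\rceil,\qquad R=\ell^2,\qquad d=\ell\lceil L^\eta\rceil .
\]

\paragraph{Step 1: independent cells.}
Let $\E^0$ denote expectation after all pairs of length at least $\sqrt\ell$ have been deleted. The probability that such a pair touches $\Lambda_L$ is smaller than any power of $1/L$. Hence, for functions of $M_L^*$ whose fourth moment is at most polynomial in $L$, the second moments under $\E$ and $\E^0$ differ by $o(1)$.

Assign each remaining pair to the cell containing its midpoint. Every pair touching $Q^\circ$ is assigned to $Q$. So under $\E^0$ the vectors
\[
\xi_Q=\sum_{(x,y)\text{ assigned to }Q}(y-x)-\hat J_Q
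\]
are i.i.d., with $\|\xi_Q\|_6\le C\ell$. By rotation invariance they have mean zero and covariance $\bar s\ell^2I$ for some number $\bar s$. Since $\E^0|\xi_Q-N_Q|^2\le C\ell^{3/2}$, we have $\bar s\to s$. Put
\[
T=\frac1L\sum_{Q\subset\Lambda_L}e_1\cdot\xi_Q .
\]
Then $\E^0T^2\le\bar s$ and $\E^0T^6\le C$. Moreover $T$ differs from $L^{-1}e_1\cdot\big(J(\Lambda_L)-\sum_{Q\subset\Lambda_L}\hat J_Q\big)$ by a boundary term of second moment $O(\ell/L)$.

We will construct a complex-valued function $G$ of $D(\Lambda_L)$, bounded by a power of $L$, such that for all large $L$
\begin{equation}\label{eq:goal}
\E^0|G|^2\le C,\qquad|\E^0[GT]|\ge c .
\end{equation}
A bounded multiple $G'$ of the real or imaginary part of $G$ then has $\E^0(T-G')^2\le\bar s-c'$, with $c'>0$ independent of $L$. This gives $s_L\le s-c'+o(1)$, contradicting $s_L\to s$.

\paragraph{Step 2: vortex statistics.}
Identify $\R^2$ with $\mathbb C$, and let $\omega_u(z)=\nabla\arg(z-u)$, so that $|\omega_u(z)|=1/|z-u|$. Let $U_\pm$ be the set of points of $d\Z^2$ within distance $L/100$ of $(0,\pm L/10)$. Fix a smooth $\chi$ equal to $1$ on $\{|z|\le1/5\}$ and to $0$ on $\{|z|\ge1/4\}$. For $u\in U_+$ and $v\in U_-$, put
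\[
\theta_{uv}(z)=\chi(z/L)\Arg\frac{z-u}{z-v}.
\]
This function jumps by $2\pi$ across the segment $[u,v]$. Its gradient off the segment extends to a smooth field $\omega_{uv}$ on $\R^2\setminus\{u,v\}$. This field equals $\omega_u-\omega_v$ for $|z|\le L/5$ and vanishes for $|z|\ge L/4$. Integrating along horizontal lines gives
\begin{equation}\label{eq:beta}
\beta_{uv}:=\frac1L\int e_1\cdot\omega_{uv}(z)\dd z=\frac{2\pi(u_2-v_2)}L\in[1,2].
\end{equation}
The \emph{core} of $u$ is $K_u=u+[-R,R]^2$, a union of cells. Define
\[
V_{uv}=\exp\Big\{i\Big(\sum_{y\in Y}\theta_{uv}(y)-\sum_{x\in X}\theta_{uv}(x)-\sum_{Q\not\subset K_u\cup K_v}\omega_{uv}(z_Q)\cdot\hat J_Q\Big)\Big\}.
\]
This is a function of $D(\Lambda_L)$. On the other hand, $\theta_{uv}(y)-\theta_{uv}(x)$ equals the line integral $\int_{[x,y]}\omega_{uv}$ modulo $2\pi$. So under $\E^0$ the variable $V_{uv}$ is a product of independent factors, one for each cell.

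\paragraph{Step 3: the factor of each cell.}
We evaluate $\E^0[V_{uv}e^{itT}]$ for $|t|\le1$, and $\E^0[V_{uv}\overline{V_{u'v'}}]$. Put $\Omega=\omega_{uv}+te_1/L$ in the first case and $\Omega=\omega_{uv}-\omega_{u'v'}$ in the second. Only cells contained in $\Lambda_L$ contribute. All estimates below are uniform in the positions of the vortices.

Suppose $Q$ lies in none of the two or four cores involved. Let $r_Q\ge R$ be the distance from $z_Q$ to the nearest of their centers. Near $Q$ we have $|\Omega|\le C/r_Q$ and $|\nabla\Omega|\le C/r_Q^2$. The phase contributed by $Q$ is
\[
\Omega(z_Q)\cdot\xi_Q+\sum_{(x,y)\text{ assigned to }Q}\int_{[x,y]}\big(\Omega-\Omega(z_Q)\big).
\]
Both terms are centered, and their $L^3$ norms are at most $C\ell/r_Q$ and $C\ell^2/r_Q^2$. By Taylor expansion, the expected factor of $Q$ is
\[
\exp\Big(-\frac{\bar s}2\int_Q|\Omega|^2+O(\ell^3/r_Q^3)\Big).
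\]
The error terms sum over $Q$ to $O(\ell/R)=o(1)$.

Next consider a core, say $K_u$, whose center occurs only once among the vortices. Its cells together contribute the phase $\pm\sum\int_{[x,y]}\omega_u$, summed over the pairs assigned to them, plus a remainder. The other fields are $O(1/d)$ near $K_u$, so the remainder has $L^1$ norm at most $CR^2/d$. By \eqref{eq:campbell}, the main term has expected factor
\[
\kappa=\exp\Big(-\int\Big(1-\cos\int_{[x,y]}\omega_u\Big)\dd\nu\Big),
\]
where the outer integral is over pairs of length less than $\sqrt\ell$ with midpoint in $K_u$. This number does not depend on $u$. For a pair with midpoint $m$, the integrand is at most $C\min\{1,|y-x|^2/|m-u|^2\}$. Hence $\kappa\ge R^{-C}=L^{-o(1)}$. Since $R^2/d=o(\kappa)$, the expected factor of the core is $(1+o(1))\kappa$. For a core whose center occurs twice, we only use that the factor has modulus at most $1$.

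\paragraph{Step 4: first and second moments.}
Put $b=\kappa^2(R/L)^{2\pi\bar s}=L^{-2\pi s+o(1)}$. The integral of $|\omega_{uv}|^2$ outside the two cores is $4\pi\log(L/R)+O(1)$. So Step 3 and \eqref{eq:beta} give
\begin{equation}\label{eq:first}
\E^0[V_{uv}e^{itT}]=(1+o(1))\,b_{uv}\exp\big(-\bar s\,t\beta_{uv}-\bar s\,t^2/2\big),
\end{equation}
where $b_{uv}\in[cb,Cb]$ does not depend on $t$.

In the second case, suppose $u\ne u'$. The field $\Omega$ has circulation $\pm2\pi$ on every circle about $u$ or $u'$ of radius between $2R$ and $|u-u'|/2$. By the Cauchy--Schwarz inequality, the integral of $|\Omega|^2$ over these two annuli is at least $4\pi\log(|u-u'|/(4R))$. The same holds for $v\ne v'$, and the four annuli are disjoint from each other and from the cores. Therefore
\begin{equation}\label{eq:second}
\big|\E^0[V_{uv}\overline{V_{u'v'}}]\big|\le Cb^2\,k(u,u')\,k(v,v'),\qquad
k(u,u')=\begin{cases}(L/|u-u'|)^{2\pi\bar s},&u\ne u',\\1/b,&u=u'.\end{cases}
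\end{equation}
Now let
\[
G=\frac1{b\,|U_+||U_-|}\sum_{u\in U_+,\,v\in U_-}V_{uv}.
\]
The average of $k$ over $U_\pm\times U_\pm$ is bounded. Off the diagonal this holds because $2\pi\bar s\to2\pi s<2$. The diagonal contributes $1/(b|U_\pm|)=L^{-2\eta+o(1)}$. Thus \eqref{eq:second} gives $\E^0|G|^2\le C$.

Applying \eqref{eq:first} at $t$ and $-t$, and using $s>0$ and $\beta_{uv}\ge1$, we get $|\E^0[G\sin(tT)]|\ge ct-o(1)$ for $0<t\le1$. On the other hand,
\[
\big|\E^0[G(\sin(tT)-tT)]\big|\le t^3\|G\|_2\|T\|_6^3\le Ct^3.
\]
Fixing a small $t$ proves \eqref{eq:goal}.
\end{proof}

\section{Negative results via Fourier duality}\label{sec:negative}

The aim of this section is the following statement.

\begin{proposition}\label{prop:pos}
For all sufficiently large $\rho$, $s(\rho)\ge1/32$.
\end{proposition}

\subsection{Two lattice problems}

Let $\T_n=(\Z/n\Z)^2$, with coordinates in $\{0,\dots,n-1\}$ and with edges oriented rightwards and upwards. A \emph{flow} $A$ is a real function on the edges, and $\dv A(v)$ is its outflow minus its inflow at $v$. The \emph{cut} consists of the $n$ edges from column $n-1$ to column $0$, and $W(A)$ is the sum of $A$ over the cut. Summation by parts gives
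\begin{equation}\label{eq:cut}
\sum_{e\text{ horizontal}}A(e)=nW(A)-\sum_vv_1\dv A(v).
\end{equation}

The first lemma says that for a circle-valued flow with little noise, $W$ can be estimated from the divergence. It is proved in Section~\ref{sec:unwrap}.

\begin{lemma}\label{lem:unwrap}
There are $\tau_0>0$ and an unbounded set $\mathcal N$ of even integers with the following property. Let $n\in\mathcal N$, and let $\varphi$ be a flow on $\T_n$ whose values are i.i.d., with an even density on $[-1/2,1/2]$ and variance at most $\tau_0$. Then some function $\hat W$ of $(\dv\varphi\bmod1)$ satisfies $\E\cos2\pi(W(\varphi)-\hat W)\ge1/2$.
\end{lemma}

The second says that for an integer-valued flow with much noise, it cannot.

\begin{lemma}\label{lem:winding}
Let $n\in\mathcal N$ and $\lambda\ge1/(16\tau_0)$. Along each edge of $\T_n$, send an independent $\mathrm{Poisson}(\lambda)$ amount from the even endpoint to the odd endpoint. The resulting flow $j$ satisfies $\E\Var(W(j)\mid\dv j)\ge1/32$.
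\end{lemma}

\begin{proof}
For flows $\varphi$ with values in $\R/\Z$, define
\[
\psi(\varphi)=\sum_m\sqrt{\P\{j=m\}}\;e^{2\pi i\langle\varphi,m\rangle},
\]
where $m$ ranges over integer flows. By Parseval's identity $|\psi|^2$ is a probability density. Under it the values $\varphi(e)$ are i.i.d.\ with an even density, and for $K\sim\mathrm{Poisson}(\lambda)$,
\[
\E\cos2\pi\varphi(e)=\sum_k\sqrt{\P\{K=k\}\P\{K=k+1\}}=\E\sqrt{\frac\lambda{K+1}}\ge\sqrt{\frac\lambda{\lambda+1}}\ge1-\frac1{2\lambda}.
\]
Since $1-\cos2\pi x\ge8x^2$ on $[-1/2,1/2]$, the representative of $\varphi(e)$ in this interval has variance at most $1/(16\lambda)\le\tau_0$.

Let $H(\varphi)$ be the sum of $\varphi$ along one horizontal circle. On the dual torus, turned by a right angle, the circulations of $\varphi$ around faces become divergences and $H$ becomes $W$. So Lemma~\ref{lem:unwrap} provides a function $\hat H$ of these circulations modulo $1$ such that $F=e^{2\pi i(H-\hat H)}$ satisfies $|\int F|\psi|^2|\ge1/2$.

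Consider the translations $\varphi\mapsto\varphi+\nabla\theta+t\one_{\rm cut}$, where $\theta:\T_n\to\R/\Z$ and $t\in\R/\Z$. They preserve the circulations and add $t$ to $H$, so they multiply $F$ by $e^{2\pi it}$. Let $\psi_{q,w}$ be the part of the sum defining $\psi$ in which $\dv m=q$ and $W(m)=w$. Its squared norm is $P(q,w):=\P\{\dv j=q,W(j)=w\}$, and the translations multiply it by the character $e^{2\pi i(tw-\langle\theta,q\rangle)}$. Functions that transform by different characters are orthogonal. Hence $F\psi_{q,w}$ is orthogonal to every $\psi_{q',w'}$ other than $\psi_{q,w+1}$. As $|F|=1$, we conclude that
\begin{equation}\label{eq:bhatt}
\frac12\le\Big|\sum_{q,w}\langle F\psi_{q,w},\psi_{q,w+1}\rangle\Big|\le\sum_{q,w}\sqrt{P(q,w)P(q,w+1)} .
\end{equation}

Let $(\pi_w)$ be a law on $\Z$ with largest atom $1-\delta$, and put $B=\sum_w\sqrt{\pi_w\pi_{w+1}}$. Then $B\le2\sqrt\delta$ by Cauchy--Schwarz, and the variance of the law is at least $\frac12(1-\sum_w\pi_w^2)\ge\delta/2\ge B^2/8$. For the conditional law of $W(j)$ given $\dv j$, inequality \eqref{eq:bhatt} says that $\E B\ge1/2$. The lemma follows.
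\end{proof}

\subsection{Proof of Proposition~\ref{prop:pos}}

Choose $h,p_0>0$ with $p\ge p_0$ on $\{|z|\le3h\}$, and tile the plane by squares of side $h$ indexed by $\Z^2$. Write $M^*$ as a union of independent Poisson processes $M^1$ and $M^2$. Here $M^1$ has constant intensity $\rho p_0$ on the pairs with $x$ in an even square and $y$ in one of its four neighbors. The numbers of pairs of $M^1$ along the edges of $\Z^2$ are independent Poisson variables with mean $\lambda=\rho p_0h^4$. Given these numbers, all endpoints are independent and uniform in their squares. Take $\rho$ so large that Lemma~\ref{lem:winding} applies.

For $n\in\mathcal N$ put $L=(n-2)h$, and place the tiling so that $\Lambda_L$ is the union of the squares indexed by $\{1,\dots,n-2\}^2$. Regard the edges that meet this index set as edges of $\T_n$, and add independent Poisson variables on the other $O(n)$ edges of $\T_n$. This defines a flow $j$ as in Lemma~\ref{lem:winding}.

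Let $\mathcal G$ be generated by $M^2$, by $\dv j$, and by the unlabeled endpoints of $M^1$ in $\Lambda_L$. Then $D(\Lambda_L)$ is $\mathcal G$-measurable. The square of $\Lambda_L$ indexed by $v$ contains exactly $|\dv j(v)|$ endpoints of $M^1$. Hence the law of $j$ given $\mathcal G$ is its law given $\dv j$.

Write each endpoint of $M^1$ as the center of its square plus an offset. The offsets in $\Lambda_L$ make a $\mathcal G$-measurable contribution to $J(\Lambda_L)$. So by \eqref{eq:cut},
\[
J_1(\Lambda_L)=hnW(j)+(\text{a $\mathcal G$-measurable term})+\zeta .
\]
The term $\zeta$ comes from the added edges and from the offsets of endpoints outside $\Lambda_L$, and it has variance $O(n)$. It follows that $L\sqrt{s_L}\ge hn/\sqrt{32}-C\sqrt n$. Let $n\to\infty$ in $\mathcal N$. \qed

\section{Hierarchical decoding}\label{sec:unwrap}

This section proves Lemma~\ref{lem:unwrap}. We lift the observation to a real function that is the divergence of $\varphi$ plus a sparse integer flow, removing the mistakes in the lift one scale at a time. Distances in this section are $\ell^\infty$ distances. The \emph{$t$-components} of a set are its connected components when points at distance at most $t$ are joined.

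\subsection{The induction}

We choose a small absolute constant $\tau$, then a large even integer $r_0$, and then $\tau_0=\min\{\tau/4,r_0^{-200}/16\}$. Put $r_{k+1}=r_k^{16}$ and $\mathcal N=\{r_K^6:K\ge1\}$, and fix $n=r_K^6$. For $0\le k\le K$ we construct a real function $b_k$ and an integer function $q_k$ on the vertices, and an integer flow $m_k$, such that
\[
b_k=\dv A_k+q_k,\qquad A_k=\varphi+m_1+\dots+m_k .
\]
They will have the following properties.
\begin{enumerate}[(H1)]
\item $b_k$ is a function of $(\dv\varphi\bmod1)$. Each value of $b_k$, $q_k$ and $m_k$ is an odd function of the values of $\varphi$ inside the ball of radius $r_k$ about its location.
\item $|q_k|\le r_k$ and $|m_k|\le r_k$ everywhere.
\item $\P\{q_k(v)\ne0\}\le r_k^{-200}$ and $\P\{m_k(e)\ne0\}\le r_k^{-10}$ for all $v$ and $e$.
\end{enumerate}
To start, let $b_0$ be the representative of $\dv\varphi$ in $(-1/2,1/2)$, let $q_0=b_0-\dv\varphi$, and let $m_0=0$. Then (H3) follows from Chebyshev's inequality.

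If (H1)--(H3) hold up to level $k$, then every deterministic flow $g$ satisfies
\begin{equation}\label{eq:mgf}
\E e^{t\langle g,A_k\rangle}\le e^{\tau t^2\|g\|_2^2}\qquad\text{whenever }|t|\,\|g\|_\infty\le r_k^{-5}.
\end{equation}
To see this, for $1\le i\le k$ split the edges into $n_i\le Cr_i^2$ classes, within each of which the values of $m_i$ are independent. These values are centered by (H1), are bounded by $r_i$, and have variance at most $r_i^{-8}$. Apply H\"older's inequality with exponent $2$ for $\varphi$ and exponent $r_in_i$ for each class at level $i$; the reciprocals sum to at most $1$. Then use $\E e^Z\le e^{\E Z^2}$, which holds for centered $Z$ with $|Z|\le1$. This gives \eqref{eq:mgf} with the constant $2\tau_0+C\sum_{i\ge1}r_i^{-5}\le\tau$.

\subsection{One step of the decoder}

Fix $k<K$ and write $r=r_k$. Put $I=2\cdot420^2+1$, $a_i=r^{6+i/I}$ for $0\le i\le I$, and $a=a_I=r^7$. For $0\le i<I$, let $\chi_i(u)$ equal $1$ for $|u|\le a_i$, equal $0$ for $|u|\ge a_{i+1}$, and be affine in $\log|u|$ in between. Define the \emph{tests}
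\[
T_{v,i}(b)=\sum_u\chi_i(u-v)\,b(u).
\]
We have $\|\nabla\chi_i\|_\infty\le r^{-6}$ and $\|\nabla\chi_i\|_2^2\le C/\log r$. Summing by parts and using \eqref{eq:mgf} with $t=\pm10^5\log r$, we obtain for small enough $\tau$
\begin{equation}\label{eq:noise}
\P\{|T_{v,i}(\dv A_k)|>1/4\}\le r^{-4000}.
\end{equation}

Say that $v$ is \emph{flagged for $b$} if $|T_{v,i}(b)|>1/4$ for some $i$. A \emph{cluster} is a $200a$-component of the set of vertices flagged for $b_k$. A \emph{repair} of a cluster $\Gamma$ is an integer function $c$ on the vertices such that:
\begin{itemize}
\item $|c|\le r$, and the support of $c$ lies within $99a$ of $\Gamma$ and is covered by $20$ balls of radius $2r$;
\item no vertex within $100a$ of $\Gamma$ is flagged for $b_k-c$.
\end{itemize}
For each cluster of diameter at most $10^4a$ that has a repair, choose one and call it $c_\Gamma$. Make the choice by a rule that depends only on $b_k$ within $101a$ of $\Gamma$ and is odd in $b_k$. This is possible because that restriction of $b_k$ is nonzero, and $c$ is a repair for $b_k$ exactly when $-c$ is one for $-b_k$. For other clusters set $c_\Gamma=0$. Put
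\[
b_{k+1}=b_k-\sum_\Gamma c_\Gamma,\qquad q'=q_k-\sum_\Gamma c_\Gamma .
\]

Now take each $2a$-component of the support of $q'$ that has diameter at most $10^4a$ and on which $q'$ sums to zero. From each of its vertices $u$, send $q'(u)$ units along a shortest path to a base point in the component. The paths and the base point depend only on the component as a set. Let $m_{k+1}$ be the total flow, and put $q_{k+1}=q'-\dv m_{k+1}$. Thus $q_{k+1}$ is $q'$ with these components erased, and $b_{k+1}=\dv A_{k+1}+q_{k+1}$.

The construction is odd and has range $O(a)$, so (H1) holds. Different repairs have disjoint supports, so $|q_{k+1}|\le|q'|\le2r$ and $|m_{k+1}|\le Cra^2\le r^{16}$. This is (H2).

\subsection{Verification of (H3)}

Call $v$ \emph{good} if, in the ball of radius $r^8$ about $v$,
\begin{enumerate}[(i)]
\item $|T_{u,i}(\dv A_k)|\le1/4$ for all $u$ and $i$, and
\item the support of $q_k$ is covered by $20$ balls of radius $2r$.
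\end{enumerate}
If (ii) fails, then $q_k$ is nonzero at $21$ points of the ball at mutual distances greater than $2r$. Its values at such points are independent. Together with \eqref{eq:noise}, this shows that $v$ fails to be good with probability at most
\begin{equation}\label{eq:notgood}
9Ir^{16}r^{-4000}+(9r^{16}r^{-200})^{21}\le r^{-3200}=r_{k+1}^{-200}.
\end{equation}

We claim that $q_{k+1}(v)=0$ if $v$ is good. All the sets in the argument have diameter $O(a)$, so we only consider those within $r^8/2$ of $v$.

\emph{Every cluster has a repair.} By (i), each flagged vertex is within $a$ of the support of $q_k$. By (ii), there are at most $20$ clusters, each of diameter at most $10^4a$, and each $2a$-component of the support of $q_k$ has diameter at most $60a$. Given $\Gamma$, let $c$ be the restriction of $q_k$ to those components that come within $a$ of $\Gamma$. It satisfies the first condition for a repair.

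For the second, let $u$ be within $100a$ of $\Gamma$. The tests at $u$ see at most one component. If they see none, or one included in $c$, then $T_{u,i}(b_k-c)=T_{u,i}(\dv A_k)$, and (i) applies. Otherwise the tests at $u$ agree on $b_k-c$ and $b_k$. In that case $u$ is not flagged for $b_k$, since it would then belong to $\Gamma$ and the component would have been included in $c$.

\emph{All remaining components sum to zero.} The repair $c_\Gamma$ affects only tests within $100a$ of $\Gamma$, and these neighborhoods are disjoint. So no vertex is flagged for $b_{k+1}$, and (i) gives $|T_{u,i}(q')|\le1/2$ for all $u$ and $i$.

The support of $q'$ is covered by $20+20^2=420$ balls of radius $2r$. Its $2a$-components therefore have diameter at most $10^4a$. The distances between its points lie in $420^2$ intervals of length $8r$, and each such interval meets at most two of the $I$ intervals $(a_i,a_{i+1})$. Choose $i$ such that $(a_i,a_{i+1})$ contains none of these distances. Since $2a_i<a_{i+1}$, being within distance $a_i$ is an equivalence relation on the support. For $u$ in the support, $T_{u,i}(q')$ is the sum of $q'$ over the class of $u$. This sum is an integer of absolute value at most $1/2$, so it is zero. Each $2a$-component is a union of classes, and the claim follows.

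By \eqref{eq:notgood}, this proves the first half of (H3). Next, $m_{k+1}$ vanishes on the edges at $v$ if $v$ is good and $q_k=0$ within $r^8$ of $v$. Hence $\P\{m_{k+1}(e)\ne0\}\le r^{-3200}+9r^{-184}\le r_{k+1}^{-10}$. The induction is complete.

\begin{proof}[Proof of Lemma~\ref{lem:unwrap}]
Put $\hat W=n^{-1}\sum_vv_1b_K(v)$. Let $g$ equal $1/n$ on horizontal edges and $0$ on vertical edges, so that $\|g\|_2=1$. With probability at least $1-n^2r_K^{-200}=1-r_K^{-188}$, the function $q_K$ vanishes identically. In that case \eqref{eq:cut} gives
\[
W(\varphi)-\hat W\equiv W(A_K)-\hat W=\langle g,A_K\rangle\pmod1 .
\]
By \eqref{eq:mgf} with $t=\pm\tau^{-1/2}$, we have $\E\langle g,A_K\rangle^2\le4\tau$. Therefore $\E\cos2\pi(W(\varphi)-\hat W)\ge1-8\pi^2\tau-2r_K^{-188}\ge1/2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:fisher}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
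Existence and monotonicity are in Lemma~\ref{lem:limit}(a). Put $\rho_c=\inf\{\rho:s(\rho)>0\}$, which is finite by Proposition~\ref{prop:pos}. For $\rho>\rho_c$, monotonicity and Proposition~\ref{prop:gap} give $1/\pi\le s(\rho)\le\rho\sigma^2$. Hence $\rho_c\ge1/(\pi\sigma^2)$. Upper semicontinuity gives $s(\rho_c)\ge1/\pi$, and monotonicity of $s(\rho)/\rho$ gives the stated bound for all $\rho\ge\rho_c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fisher}]
The set $M_L^*$ is a finite Poisson process whose intensity is $\rho\,p(y-x-\mu)$ on the pairs touching $\Lambda_L$. Its score for $\mu_1$ at $\mu=0$ is the centered variable $J_1(\Lambda_L)/\sigma^2$. The score of $D(\Lambda_L)$ is the conditional expectation $\hat J_1(\Lambda_L)/\sigma^2$. The ratio of their variances is $1-s_LL^2/\Var J_1(\Lambda_L)$, and $\Var J_1(\Lambda_L)\sim\rho\sigma^2L^2$.
\end{proof}

\section{Error components of a posterior sample}\label{sec:paths}

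Put $w(x,y)=\rho\,p(y-x)$. Given $D(\Lambda_L)$, a configuration consists of a partial matching of the observed points, together with a partner outside $\Lambda_L$ for each unmatched point. Its posterior density is proportional to the product of $w$ over its pairs. So exchanging $M_L^*$ and $\tilde M_L$ on an error component preserves their joint law. Given the union of the two matchings, the two halves of each component are thus allotted to them by independent fair coins.

For a function $h$ on $\R^2$, let $H$ and $\tilde H$ be the sums of $h(y)-h(x)$ over $M^*_L$ and $\tilde M_L$. Their difference telescopes along each component. Hence
\begin{equation}\label{eq:signs}
H-\tilde H=\sum_{\text{error paths }\gamma}\pm\big(h(z_\gamma)-h(z'_\gamma)\big),
\end{equation}
where $z_\gamma,z'_\gamma$ are the ends of $\gamma$ and the signs are conditionally independent and uniform. In particular, with $\Delta_\gamma=(z_\gamma-z_\gamma')_1$,
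\begin{equation}\label{eq:sumsq}
\E\sum_\gamma\Delta_\gamma^2=2s_LL^2 .
\end{equation}

\subsection{Detecting unmatched points}

Let $A=(A_1,A_2)$ consist of two finite point sets of equal size, one for each frame. Let $Z(A)$ be the sum, over perfect matchings of $A_1$ with $A_2$, of the product of the weights $w$. When $Z(A)>0$, a \emph{Gibbs matching} of $A$ is one chosen with probability proportional to this product, and we define
\[
R_r(A)=\sum_{x\in A_1,\ y\in A_2,\ |x-y|\ge r}\frac{Z(A-x-y)}{Z(A)} .
\]
For a bounded Borel set $U$, let $M^*[U]$ consist of the pairs with \emph{both} endpoints in $U$, and let $A(U)$ be the two sets of their endpoints. The law of $A(U)$ has density $e^{-\nu(U\times U)}Z(A)$ with respect to $\sum_k(k!)^{-2}\,\mathrm{d}x_1\cdots\mathrm{d}x_k\,\mathrm{d}y_1\cdots\mathrm{d}y_k$. Given $A(U)$, the set $M^*[U]$ is a Gibbs matching. The form of the density gives, for any $\phi\ge0$,
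\begin{equation}\label{eq:insert}
\E\big[R_r(A(U))\,\phi(A(U))\big]\le\iint_{x,y\in U,\ |x-y|\ge r}\E\,\phi(A(U)+x+y)\dd x\dd y .
\end{equation}

\begin{lemma}\label{lem:defect}
If $s(\rho)=0$, then $\P\{R_r(A(U))>1/r\}\to0$ as $r\to\infty$, uniformly over sets $U$ of diameter at most $30r$.
\end{lemma}

\begin{proof}
Let $k=\lfloor\frac13\log_{10}r\rfloor$ and $t_i=10^i\sqrt r$ for $1\le i\le k$, so that $t_k\le r^{5/6}$. Let $S_{u,i}$ be the statistic \eqref{eq:St} at scale $t_i$, translated to have center $u$. Say that $u$ \emph{raises an alarm} if $|S_{u,i}|\ge1/2$ for at least half of the indices $i$.

Condition on the event that no pair of length at least $\sqrt r$ touches the disc of radius $r$ about $u$. Then $S_{u,i}$ depends only on the pairs touching the $i$th annulus, because all other pairs cancel in \eqref{eq:St}. No pair touches two of the annuli, so the $S_{u,i}$ are conditionally independent. Taking $\delta$ in Lemma~\ref{lem:limit}(b) to be a small absolute constant, we get for large $r$
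\[
\P\{u\text{ raises an alarm}\}\le2^k(2\delta)^{k/2}+Cr^2e^{-\alpha\sqrt r}\le r^{-10}.
\]
Now insert a point $x$ into $X$ and a point $y$ into $Y$, with $|x-u|\le1$ and $|x-y|\ge r$. Every $S_{u,i}$ decreases by exactly $1$. So if $u$ raised no alarm before the insertion, it raises one afterwards.

Let $\phi(A)$ be the probability that no $u\in\Z^2$ within distance $1$ of $U$ raises an alarm, when the data consist of $A$ and the endpoints of $M^*\setminus M^*[U]$. The latter process is independent of $A(U)$. Hence $\E[1-\phi(A(U))]\le Cr^{-8}$, and the integrand in \eqref{eq:insert} is at most $r^{-10}$. Therefore
\[
\P\{R_r>1/r\}\le r\,\E[R_r\phi]+\E[1-\phi]\le Cr^{-5}.\qedhere
\]
\end{proof}

\subsection{Switching along a path}

Say that matchings $M,M'$ have an \emph{$r$-crossing} if $M\triangle M'$ contains a path whose first and last edges belong to $M$ and are at distance at least $r$ from each other.

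\begin{lemma}\label{lem:switch}
Let $M$ and $M'$ be independent Gibbs matchings of $A$ and $A'$. The probability that they have an $r$-crossing is at most $\|w\|_\infty^2R_r(A)R_r(A')$.
\end{lemma}

\begin{proof}
Such a path has an odd number of edges. Write it as $x,y',\dots,x',y$, where $x,x'$ belong to the first frame and $y,y'$ to the second. Then $|x-y|\ge r$ and $|x'-y'|\ge r$. Delete the edges $(x,y')$ and $(x',y)$ from $M$, and exchange $M$ and $M'$ along the part of the path from $y'$ to $x'$. This produces perfect matchings $M_1$ of $A-x-y$ and $M_2$ of $A'-x'-y'$.

The product of the weights of $M$ and $M'$ equals that of $M_1$ and $M_2$ times $w(x,y')w(x',y)$. For fixed $x,y,x',y'$ the operation is injective, since the exchanged path is the component of $y'$ in $M_1\cup M_2$. Sum over the four points and divide by $Z(A)Z(A')$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:paths}(a)}

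Let $\rho<\rho_c$, so that $s(\rho)=0$. Fix a small absolute constant $\epsilon$ and then a large $r$. For $v\in\Z^2$, let $B_v=rv+[-10r,10r]^2$ and $U_v=B_v\cap\Lambda_L$. Define $\tilde M[U_v]$ and $\tilde A(U_v)$ from $\tilde M_L$ as $M^*[U_v]$ and $A(U_v)$ were defined from $M^*$. Call $v$ \emph{bad} if one of the following holds:
\begin{enumerate}[(1)]
\item $R_r(A(U_v))>1/r$;
\item $R_r(\tilde A(U_v))>1/r$;
\item the segment of some pair of $M_L^*$ of length greater than $r$ meets $B_v$;
\item the same is true of $\tilde M_L$;
\item neither (1) nor (2) holds, and $M^*[U_v]$ and $\tilde M[U_v]$ have an $r$-crossing.
\end{enumerate}

\emph{Long components pass only through bad sites.} Suppose an error component of diameter at least $30r$ meets $rv+[-r/2,r/2]^2$, and that (3) and (4) fail. Then the component contains a path in $B_v$ with edges of length at most $r$ and with ends at distance at least $7r$. Remove one or two edges from each end, so that the new end edges belong to $M_L^*$. All remaining vertices have degree two in the component and so lie in $\Lambda_L$. The new end edges are at distance at least $r$. This is an $r$-crossing in $U_v$, so $v$ is bad.

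\emph{Bad sites are rare.} Take $m$ sites with disjoint boxes. We claim that any one of the five conditions holds at all of them with probability at most $(2\epsilon)^m$.

For (1) and (2), this follows from independence and Lemma~\ref{lem:defect}, since $\tilde M_L$ has the law of $M^*_L$.

For (3) and (4), let $k(x,y)$ be the number of these boxes met by $[x,y]$ if $|y-x|>r$, and $0$ otherwise. Then $k\le C|y-x|/r$. By the exponential Markov inequality, the probability is at most
\[
\epsilon^m\exp\Big(\int(\epsilon^{-k}-1)\dd\nu\Big)\le\epsilon^m\exp\Big(Cm\int_{|z|>r}|z|^2\epsilon^{-C|z|/r}p(z)\dd z\Big)\le(2\epsilon)^m .
\]

For (5), condition on $A(U_v)$ and $\tilde A(U_v)$ at the $m$ sites, and on all pairs of $M_L^*$ and $\tilde M_L$ that are contained in none of these sets $U_v$. For each of the two matchings, its part of this information determines $D(\Lambda_L)$. So the $2m$ matchings $M^*[U_v]$ and $\tilde M[U_v]$ are conditionally independent Gibbs matchings. Lemma~\ref{lem:switch} gives the bound $(\|w\|_\infty^2/r^2)^m$, which proves the claim.

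It follows that all $m$ sites are bad with probability at most $5\cdot2^m(2\epsilon)^{m/5}$.

\emph{Conclusion.} Suppose a component of diameter at least $t\ge30r$ meets the disc $B$. Then there is a self-avoiding path of $n=\lfloor t/(10r)\rfloor$ bad sites, with diagonal steps allowed, that starts at one of at most four given sites. There are at most $4\cdot8^n$ candidate paths, and each contains at least $n/41^2$ sites with disjoint boxes. For small $\epsilon$, a union bound gives \eqref{eq:exp}. Every component has a vertex in $\Lambda_L$, so a second union bound gives the estimate $C\log L$.

Finally, cover $\Lambda_L$ by the unit squares $S$ of a grid. Let $d_S$ be the largest diameter of an error component meeting $S$. Let $n_S$ count the pairs of $M_L^*$ and $\tilde M_L$ with one endpoint in $S\cap\Lambda_L$ and the other outside $\Lambda_L$. Every error path contains such a pair for some $S$. We have $\E d_S^4\le C$ and $\E n_S^2\le Ce^{-\alpha\dist(S,\Lambda_L^c)}$. By \eqref{eq:sumsq} and Cauchy--Schwarz, $2s_LL^2\le\sum_S\E[n_Sd_S^2]\le CL$. \qed

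\subsection{Proof of Theorem~\ref{thm:paths}(b)}

Let $\rho\ge\rho_c$, so that $s>0$. We first show that paths with nearby ends contribute little to \eqref{eq:sumsq}. For $r=\epsilon L\ge1$, put
\[
h(z)=r\,e^{iz_1/r}\big(1-\dist(z,\Lambda_L^c)/r\big)_+ .
\]
This function is $2$-Lipschitz, equals $re^{iz_1/r}$ outside $\Lambda_L$, and vanishes at depth greater than $r$ inside $\Lambda_L$. By \eqref{eq:campbell}, $\E|H|^2\le CLr$. Since $|e^{ix}-1|^2\ge x^2/2$ for $|x|\le1$, identity \eqref{eq:signs} gives
\[
\E\sum_{\gamma:\,|\Delta_\gamma|\le r}\Delta_\gamma^2\le2\,\E|H-\tilde H|^2\le C\epsilon L^2 .
\]
Fix $\epsilon$ small. By \eqref{eq:sumsq}, the variable $\Sigma=\sum_{\gamma:\,|\Delta_\gamma|>\epsilon L}\Delta_\gamma^2$ has $\E\Sigma\ge sL^2$ for large $L$.

Now use \eqref{eq:signs} with $h(z)=z_1$. Conditional Jensen's inequality and \eqref{eq:moments} give
\[
\E\Sigma^2\le\E\Big(\sum_\gamma\Delta_\gamma^2\Big)^2\le16\,\E J_1(\Lambda_L)^4\le CL^4.
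\]
Therefore $\P\{\Sigma>0\}\ge(\E\Sigma)^2/\E\Sigma^2\ge c$. \qed

\appendix

\section{Poisson identities}\label{app}

Since $p$ is even, $\nu$ is invariant under exchanging $x$ and $y$. For real $g\in L^1(\nu)\cap L^2(\nu)$ with $g(x,y)=-g(y,x)$, Campbell's formulas therefore give
\begin{equation}\label{eq:campbell}
\E\sum_{M^*}g=0,\qquad\E\Big(\sum_{M^*}g\Big)^2=\int g^2\dd\nu,\qquad\E\exp\Big(i\sum_{M^*}g\Big)=\exp\Big(-\int(1-\cos g)\dd\nu\Big).
\end{equation}
The $k$th cumulant of the sum is $\int g^k\dd\nu$. For a square $U$ of side $\ell\ge1$, each coordinate of $J(U)$ is thus centered with cumulants $O(\ell^2)$. Conditional expectation is a contraction in $L^6$, so
\begin{equation}\label{eq:moments}
\|J(U)\|_6+\|\hat J(U)\|_6+\|N(U)\|_6\le C\ell ,
\end{equation}
uniformly for $\rho$ in bounded sets.

The Fock space representation \cite[Theorem~18.1]{LP} states that a square-integrable function $F$ of a Poisson process with intensity $\nu$ satisfies
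\[
\Var F=\sum_{k\ge1}\frac1{k!}\int\big(\E\,\mathsf D^kF\big)^2\dd\nu^k,
\]
where $\mathsf D^k$ is the $k$-fold add-one-point difference operator. Let $M^\theta$ be obtained by keeping each pair of $M^*$ independently with probability $\theta$. As a function of $M^\theta$, whose intensity is $\theta\nu$, the variable $\E[F\mid M^\theta]$ has the same expected differences as $F$. Hence
\begin{equation}\label{eq:thin}
\Var\E[F\mid M^\theta]\le\theta\Var F .
\end{equation}
Its use in Lemma~\ref{lem:limit} parallels the proof that Fisher information is monotone along the central limit theorem \cite{ABBN}.

\end{document}
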